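\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\pf}{\noindent{\it Proof: }}
\newcommand{\qed}{\hfill$\square$\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{The topology of Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $G=\Cr_n(k)$ be the Cremona group of birational transformations of $\PP^n$ over $k$, where $k$ is $\R$ or $\C$ and $n\geq 2$. It is filtered by degree:
$$\PGL_{n+1}(k)=G_1\subset G_2\subset G_3\subset\cdots,\qquad G=\bigcup_d G_d .$$
The problem of making $G$ into an infinite-dimensional space goes back to Shafarevich and Mumford (see the introduction of \cite{bf}). In answer to a question of Serre, Blanc and Furter \cite{bf} constructed the {\it Euclidean topology}. It is defined on each $G_d$ by convergence of coefficients, and it makes $G$ a Hausdorff topological group.

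Serre had also asked whether the Cremona groups with $n\geq3$ are connected. Blanc \cite{blanc} proved this for the Zariski topology, and Blanc and Zimmermann \cite{bz} proved that $G$ is path-connected in the Euclidean topology. This leaves the problem of finding the homotopy type of $G$. As far as we know, not even the fundamental group has been computed for any $n\geq2$. The usual tools are missing: $G$ is not an ind-variety, and in the Zariski topology $\Cr_n(\C)$ is not even homeomorphic to one (\cite{bf}, Theorems 1 and 2).

For $n\geq3$ we determine not only the homotopy type but the homeomorphism type. Let $\R^\infty$ be the direct limit of $\R\subset\R^2\subset\cdots$.

\begin{theorem}\label{main}
For every $n\geq 3$, the groups $\Cr_n(\R)$ and $\Cr_n(\C)$ are contractible. In fact each of them is homeomorphic to $\R^\infty$.
\end{theorem}

One consequence is that the space of all homaloidal linear systems on $\PP^n$ is a classifying space for $\PGL_{n+1}(k)$.

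Our strategy comes from the work of Gutzwiller and Mitchell \cite{gm} on Birkhoff varieties. They deform a neighborhood of a subvariety into the subvariety by a $\C^\times$-flow, and then use infinite-dimensionality to show that the part left outside the neighborhood has no effect on the homotopy type. Our flow is conjugation by the dilations of $\A^n$ towards a line $L$. Let $\Gamma\subset G$ be the subgroup of maps that are local isomorphisms at the generic point of $L$ and restrict to the identity on $L$. Roughly speaking, a family in $\Gamma$ is {\it controlled} if it has bounded degree and its limits are uniform near some point of $L$; the definition is in \S3.

\begin{theorem}\label{flow}
Every controlled family is null-homotopic in $G$.
\end{theorem}

The harder step is to move a family into the region where the flow applies. No point of $\A^n$ avoids the exceptional hypersurfaces of all the elements of $G_d$. Curves, however, form an infinite-dimensional space, and there is a curve $c$ that lies in none of these hypersurfaces. We straighten all the image curves $f(c)$, $f\in G_d$, at the same time, and obtain:

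\begin{theorem}\label{straight}
If $n\geq3$, then for each $d$ the inclusion $G_d\subset G$ is homotopic to a controlled family.
\end{theorem}

These two theorems show that all homotopy groups of $G$ vanish. Theorem~\ref{main} then follows from Sakai's characterization of $\R^\infty$ \cite{sakai}. The straightening needs three coordinates, and we do not know whether the plane Cremona groups are contractible. For them we prove the following.

\begin{theorem}\label{plane}
a) $\Cr_2(\R)$ and $\Cr_2(\C)$ are manifolds modeled on $\R^\infty$.

b) $\Cr_2(\C)$ is simply-connected.
\end{theorem}

Several of the steps have precedents. The degeneration of a single Cremona transformation to its derivative is due to Blanc \cite{blanc} along a hyperplane, and is used in \cite{bz} at a point. Lemma~\ref{matrix} is an elementary relative of Gaitsgory's contractibility theorem for spaces of rational maps \cite{gaitsgory}. That a single rational curve in $\PP^n$, $n\geq 3$, can be straightened is a case of a theorem of Mella and Polastri \cite{mp} (see also \cite{ccmrz}), and the method of projections and shears is familiar from affine embedding theorems \cite{kaliman,srinivas}. The new point is to straighten continuously through families in which the degree drops. We do this with a weighted interpolation formula, to which the disappearing branches of a curve contribute nothing in the limit.

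\bigskip

\noindent{\it Organization:} Notation and a continuity criterion are in \S2. Theorem~\ref{flow} is proved in \S3. In \S4 we choose the curve $c$, together with a plane projection that is good for all of its images (Lemma~\ref{project}). In \S5 we invert the projection (Lemma~\ref{inverse}) and prove Theorem~\ref{straight}. Theorems~\ref{main} and \ref{plane} are proved in \S6. An appendix contains the point-set topology that we need.

\section{Preliminaries}

Topological terms refer to Euclidean topologies. Transformations are written in affine coordinates $x_1,\dots,x_n$. Rational maps over $k$ are evaluated at complex points, even when $k=\R$. We recall that a rational function which extends holomorphically to a neighborhood of a point is regular there.

\subsection{Notation}

\noindent{\it Degrees.} A {\it presentation} of a rational map $f:\A^l\dashrightarrow\A^m$ is a tuple of polynomials $h=(h_0,\dots,h_m)$ with $h_0\neq0$ and $f=(h_1/h_0,\dots,h_m/h_0)$. The degree of $f$ is the least $d$ for which there is a presentation by polynomials of degree $\leq d$. On $G$ this is the usual degree, and $G_d=\{f\in G:\deg f\leq d\}$. We have $\deg fg\leq\deg f\deg g$, and $\deg f^{-1}\leq(\deg f)^{n-1}$ by \cite{bcw}, Theorem 1.5. A set of rational maps is {\it bounded} if their degrees are bounded. Arithmetic operations, differentiation and composition preserve boundedness.

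\bigskip

\noindent{\it The Euclidean topology.} Let $W_d$ be the projective space of nonzero $(n+1)$-tuples of polynomials of degree $\leq d$ in $k[x_1,\dots,x_n]$. The presentations of elements of $G$ form a Zariski locally closed subset $H_d\subset W_d$ (\cite{bf}, Lemma 2.4). We give $G_d$ the quotient topology for the natural map $\pi_d:H_d\to G_d$, and $G$ the direct limit topology. By \cite{bf}, \S5, $G$ is a Hausdorff topological group, each $G_d$ is a closed subspace, and each compact subset of $G$ lies in some $G_d$. Moreover $\pi_d$ is proper and $G_d$ is metrizable (Proposition~\ref{semi}).

\bigskip

\noindent{\it Local convergence.} For rational maps $f_j$ and $f$, we say that $f_j\to f$ {\it near} $x$ if $x$ has a neighborhood on which $f$ and all but finitely many $f_j$ are regular, and on which $f_j\to f$ uniformly. If also $g_j\to g$ near $f(x)$, then $g_jf_j\to gf$ near $x$.

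\subsection{A continuity criterion}

\begin{lemma}\label{conv}
Let $f_j,f\in G_d$.

a) If $f_j\to f$ in $G$, then along a subsequence there are presentations $h^{(j)}$ of $f_j$ and $h$ of $f$, of degree $\leq d$, with $h^{(j)}\to h$. Along this subsequence, $f_j\to f$ near every point at which $h_0\neq0$.

b) If $f_j\to f$ near some point of $\C^n$, then $f_j\to f$ in $G$.
\end{lemma}

\pf Part (a) holds because $\pi_d$ is proper. For (b), choose presentations $h^{(j)}$ of degree $\leq d$ and norm one. Every subsequence has a further subsequence converging to some $h\neq0$. On an open set, and hence identically, we have $(h_1,\dots,h_n)=h_0f$. So $h_0\neq 0$ and $h$ presents $f$. Now use the continuity of $\pi_d$. \qed

\begin{corollary}\label{criterion}
Let $Y$ be metrizable, and let $\Phi:Y\to G$ have bounded image. Suppose every convergent sequence $y_j\to y$ has a subsequence along which $\Phi(y_j)\to\Phi(y)$ near some point. Then $\Phi$ is continuous.
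\end{corollary}

The point in the corollary may depend on the subsequence.

\section{The flow}

Write $x=(x',x_n)$ with $x'\in\A^{n-1}$, and similarly $g=(g',g_n)$. Let $L$ be the line $x'=0$, and put $\delta_t(x)=(tx',x_n)$. Recall that $g\in\Gamma$ if $g(0,s)=(0,s)$ and $g$ is a local isomorphism at $(0,s)$, for all but finitely many $s\in\C$.

Let $Y$ be metrizable. A map $y\mapsto g_y$ from $Y$ to $\Gamma$ is a {\it controlled family} if its image is bounded and every convergent sequence $y_j\to y$ has a subsequence along which $g_{y_j}\to g_y$ near some point of $L(\C)$. By Corollary~\ref{criterion}, such a map is continuous.

\subsection{The normal derivative}

For $g\in\Gamma$ let $A_g(s)=(\partial g'/\partial x')(0,s)$. The derivative of $g$ at $(0,s)$ is block triangular, with diagonal blocks $A_g(s)$ and $1$. Hence $A_g\in\GL_{n-1}(k(s))$. Define elements of $G$ by
$$g^t=\delta_t^{-1}g\,\delta_t\quad(0<t\leq1),\qquad g^0(x)=(A_g(x_n)x',x_n).$$

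\begin{lemma}\label{attract}
For a controlled family, the map $Y\times[0,1]\to G$, $(y,t)\mapsto g_y^t$, is continuous.
\end{lemma}

\pf The image is bounded. Let $(y_j,t_j)\to(y,t)$. Along a subsequence, $g_{y_j}\to g_y$ uniformly on a polydisc $P$ centered on $L$. If $g\in\Gamma$ is regular on $P$, then for $x\in P$ and all $t\in[0,1]$,
$$g^t(x)=\Big(\int_0^1\frac{\partial g'}{\partial x'}(\tau tx',x_n)\,x'\,d\tau,\ \ g_n(tx',x_n)\Big).$$
The derivatives of the $g_{y_j}$ converge uniformly on any smaller concentric polydisc. Hence $g_{y_j}^{t_j}\to g_y^t$ uniformly there, and Corollary~\ref{criterion} applies. \qed

\noindent{\it Remark:} Control plays the role of strong attractivity in \cite{gm}, and continuity alone would not suffice. For $n=3$, the maps $(x_1,\,x_2(x_1+2\epsilon)/(x_1+\epsilon),\,x_3)$ lie in $\Gamma$ and tend to the identity as $\epsilon\to0$. Yet their normal derivative is $\mathrm{diag}(1,2)$ for every $\epsilon\neq0$.

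\subsection{Contracting the limit}

\begin{lemma}\label{matrix}
For a controlled family, the map $y\mapsto g_y^0$ is homotopic in $G$ to the constant map $1$.
\end{lemma}

\pf Write $A_y=A_{g_y}$. Choose $m$ greater than the degrees of all entries of all the $A_y$, so that $s^{-m}A_y(s)\to0$ as $s\to\infty$. Put
$$A_{y,t}(s)=(1-t)A_y(s)+ts^mI .$$
This matrix is invertible over $k(s)$. For $t=0$ we know this already, and for $t>0$ it follows from $s^{-m}A_{y,t}(s)\to tI$. The transformations $(A_{y,t}(x_n)x',x_n)$ depend continuously on $(y,t)$, by the convergence of derivatives used above and Corollary~\ref{criterion}. At $t=1$ they all equal $(x_n^mx',x_n)$. Finally, the path $(((1-t)x_n^m+t)x',x_n)$ joins this element to $1$. \qed

Lemmas~\ref{attract} and \ref{matrix} together prove Theorem~\ref{flow}.

\section{A curve in general position}

In this section and the next, $n\geq3$ and $d$ are fixed. We will consider convergent sequences $f_j\to f$ in $G_d$. Objects attached to $f_j$ carry a subscript $j$, and those attached to $f$ do not. A statement holds for {\it general} $s_0$ if it holds for all $s_0\in\C$ outside a finite set, which may depend on the subsequence chosen. Statements about a single $f$ are obtained by taking the constant sequence.

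\subsection{The curve}

Let $M=d+d^n+1$, and set
$$c(s)=(s^M,s^{M^2},\dots,s^{M^{n-1}},s).$$
This is Kronecker's substitution. Distinct monomials of degree $<M$ restrict to distinct powers of $s$, so no nonzero polynomial of degree $<M$ vanishes on $c$.

In particular, if $h$ is a presentation of $f\in G_d$ of degree $\leq d$, then neither $h_0$ nor any $h_1-\lambda h_0$ with $\lambda\in\C$ vanishes on $c$. So the curve
$$\gamma=f\circ c=(\gamma^1,\dots,\gamma^n)\in k(s)^n$$
is defined, and its first coordinate $z=\gamma^1$ is nonconstant. The degree of $\gamma$ is at most $e=dM^{n-1}$.

\begin{lemma}\label{curve}
Let $f_j\to f$ in $G_d$. After passing to a subsequence, the following hold for general $s_0$.

a) $f$ is a local isomorphism at $c(s_0)$, and $f_j\to f$ near $c(s_0)$. In particular $\gamma_j\to\gamma$ near $s_0$.

b) If $s_j\in\C$ is not a pole of $\gamma_j$ and $\gamma_j(s_j)\to\gamma(s_0)$, then $s_j\to s_0$. The same is true along any further subsequence.
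\end{lemma}

\pf We have $f_j^{-1}\to f^{-1}$ in $G_{d'}$, where $d'=d^{n-1}$. Apply Lemma~\ref{conv}a to both sequences, obtaining limit presentations $h$ of $f$ and $h'$ of $f^{-1}$. Then
$$Q=h_0\cdot\big(h_0^{d'}\,(h'_0\circ f)\big)$$
is a product of two nonzero polynomials, of total degree at most $d+dd'<M$. So $Q(c(s_0))\neq0$ for general $s_0$. For such $s_0$ we have $f_j\to f$ near $c(s_0)$ and $f_j^{-1}\to f^{-1}$ near $\gamma(s_0)$. This gives (a).

Let $\phi_j$ and $\phi$ be the last coordinates of $f_j^{-1}$ and $f^{-1}$. By (a) for constant sequences, $\phi_j\circ\gamma_j=s$ and $\phi\circ\gamma=s$. In the situation of (b), $\phi_j$ is regular at $\gamma_j(s_j)$ for large $j$, and $s_j=\phi_j(\gamma_j(s_j))\to\phi(\gamma(s_0))=s_0$. \qed

\subsection{Sheets}

The degree of $z_j:\PP^1\to\PP^1$ may drop in the limit. For instance $s+1/(js)$ has two inverse branches, and one of them tends to the constant $0$. The next lemma says that branches always disappear in this way. We use $Z$ for the coordinate on the target of $z$.

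\begin{lemma}\label{sheets}
After passing to a further subsequence, all $z_j$ have the same degree $r\geq r_0=\deg z$, and there are points $\beta_\nu\in\PP^1(\C)$, $r_0<\nu\leq r$, with the following property. For general $s_0$ there is a disc $\Delta$ about $Z_0=z(s_0)$ such that:

a) Over $\Delta$, the map $z$ has $r_0$ distinct holomorphic inverse branches $\sigma_\nu:\Delta\to\C$, avoiding the poles of $\gamma$, with $\sigma_1(Z_0)=s_0$. For large $j$, the map $z_j$ has $r$ distinct holomorphic inverse branches $\sigma_{j,\nu}:\Delta\to\C$, avoiding the poles of $\gamma_j$.

b) For $\nu\leq r_0$, we have $\sigma_{j,\nu}\to\sigma_\nu$ and $\gamma_j\circ\sigma_{j,\nu}\to\gamma\circ\sigma_\nu$ uniformly.

c) For $\nu>r_0$, we have $\sigma_{j,\nu}\to\beta_\nu$ uniformly in the spherical metric, and $\beta_\nu\neq s_0$.
\end{lemma}

\pf We may assume that the degree $r$ is constant. Write $z_j=p_j/q_j$, where $(p_j,q_j)$ is a pair of coprime binary forms of degree $r$ and has norm one. We may assume $(p_j,q_j)\to(p,q)$. Then $z=p/q$ by Lemma~\ref{curve}a. Let the $\beta_\nu$ be the zeros of the greatest common divisor of $p$ and $q$, listed with multiplicity.

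Let $\Sigma_j\subset\PP^1(\C)$ consist of the critical values of $z_j$ and its values at $\infty$ and at the poles of $\gamma_j$. Define $\Sigma$ in the same way for $\gamma$. The $\Sigma_j$ have bounded cardinality, so we may assume that they converge to a finite set $\Sigma'$. For general $s_0$, the point $Z_0$ lies outside $\Sigma\cup\Sigma'\cup\{z(\beta_\nu)\}$, and $\gamma_j\to\gamma$ near each point of $z^{-1}(Z_0)$. Then (a) holds on a neighborhood of a small closed disc $\overline\Delta$.

The divisor of $p_j-Zq_j$ converges to that of $p-Zq$, uniformly for $Z\in\overline\Delta$. The latter divisor is $\sum_{\nu\leq r_0}\sigma_\nu(Z)+\sum_{\nu>r_0}\beta_\nu$. The compact sets $\sigma_\nu(\overline\Delta)$ are disjoint from each other and from the $\beta_\nu$. Since $\overline\Delta$ is connected, for large $j$ each branch of $z_j^{-1}$ stays close to just one of these sets or points. Numbering the branches accordingly gives (b) and (c). \qed

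\subsection{A plane projection}

For a new variable $U$, put
$$\Theta(s,U)=\gamma^2(s)+U\gamma^3(s)+\dots+U^{n-2}\gamma^n(s).$$
We will replace $\gamma$ by the plane curve $(z,\theta)$, where $\theta(s)=\Theta(s,z(s)^N)$. The function $\theta$ must separate the first sheet from all the others, including those that disappear.

\begin{lemma}\label{project}
There is an integer $N\geq 1$, depending only on $n$ and $d$, with the following property. Let $f_j\to f$ be as in Lemma~\ref{sheets}. After passing to a further subsequence, for general $s_0$ one can shrink $\Delta$ and find $\epsilon>0$ so that
$$|\theta_j(\sigma_{j,\nu}(Z))-\theta(s_0)|\geq\epsilon$$
for all $\nu\neq1$, all $Z\in\Delta$ and all large $j$.
\end{lemma}

\pf Let $w$ be a presentation of $\gamma_j$ of degree $\leq e$. Let $F_j(Z,T,U)$ be the resultant with respect to $s$ of $p_j-Zq_j$ and $w_0T-\sum_{i\geq2}U^{i-2}w_i$. It has degree at most $ne$, and
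\begin{equation}\label{product}
F_j(Z,T,U)=\lambda_j(Z)\prod_{\nu=1}^r\big(T-\Theta_j(\sigma_{j,\nu}(Z),U)\big).
\end{equation}
Here $\lambda_j$ is a polynomial, and it is nonzero because $w_0$ does not vanish identically on any branch. Rescale $F_j$ to have norm one, and pass to a subsequence with $F_j\to F\neq0$. We claim that
$$P(s,U)=\frac{\partial F}{\partial T}\big(z(s),\Theta(s,U),U\big)$$
is a nonzero element of $\C(s)[U]$.

To see this, fix a general $s_0$ with $F(Z_0,T,U)\neq0$. At $Z=Z_0$, the $r$ factors in (\ref{product}) lie in the vector space with basis $T,1,U,\dots,U^{n-2}$. Along a subsequence they converge projectively to nonzero elements $\ell_1,\dots,\ell_r$ of this space, and $F(Z_0,T,U)$ is a nonzero multiple of $\ell_1\cdots\ell_r$. We can take $\ell_1=T-\Theta(s_0,U)$. If $\ell_\nu$ is proportional to $\ell_1$, then comparing coefficients gives $\gamma_j(\sigma_{j,\nu}(Z_0))\to\gamma(s_0)$. By Lemma~\ref{curve}b we get $\sigma_{j,\nu}(Z_0)\to s_0$, and so $\nu=1$ by Lemma~\ref{sheets}. Thus none of $\ell_2,\dots,\ell_r$ becomes zero under the substitution $T=\Theta(s_0,U)$. Hence $P(s_0,U)\neq0$, as claimed.

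Write $P=\sum_i P_i(s)U^i$. Since $\deg F\leq ne$ and $\deg\gamma\leq e$, the degrees of the $P_i$ are at most some $E$ depending only on $n$ and $d$. Take $N=2E+1$. At a pole of $z$ in $\PP^1(\C)$, each nonzero $P_i$ has order between $-E$ and $E$. The nonzero terms $P_iz^{iN}$ therefore have distinct orders there, and $P(s,z(s)^N)\neq0$.

Now put $F_j^*(Z,T)=F_j(Z,T,Z^N)$, and define $F^*$ similarly. For general $s_0$, we have just shown that $T_0=\theta(s_0)$ is a simple zero of $F^*(Z_0,T)$. By Rouch\'e's theorem, there are $\epsilon>0$ and a smaller $\Delta$ such that for $Z\in\Delta$ and large $j$, the polynomial $F_j^*(Z,T)$ has exactly one zero in $|T-T_0|<\epsilon$, counted with multiplicity. By (\ref{product}), its zeros are the numbers $\theta_j(\sigma_{j,\nu}(Z))$. After shrinking $\Delta$ once more, the zero with $\nu=1$ lies in this disc for large $j$. So the others lie outside it. \qed

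We fix this $N$ from now on.

\section{Straightening}

\subsection{Inverting the projection}

We need a rational function $\psi(Z,T)$ with $\psi(z(s),\theta(s))=s$. Ordinary Lagrange interpolation over the sheets of $z$ gives one, but a sheet that disappears may leave a contribution in the limit. We therefore weight each sheet by its derivative. For $f\in G_d$ and $m=2,3$, put
$$S_m(Z,T)=\sum_{z(\sigma)=Z}\ \frac{1}{z'(\sigma)\,(Z^2-\sigma)^m\,(T-\theta(\sigma))}.$$

Since $z$ is nonconstant and $s$ is not a square in $k(s)$, the function
$$\frac1{z'(s)\,(z(s)^2-s)^m\,(T-\theta(s))}$$
is defined, and $S_m$ is its trace from $k(s,T)$ to $k(z,T)$. Thus $S_m\in k(Z,T)$. The $S_m$ form a bounded set as $f$ ranges over $G_d$. Indeed, write the displayed function as $\alpha/\alpha'$ with $\alpha,\alpha'\in k[s,T]$ of bounded degree, and write $z=p/q$ in lowest terms. Up to sign, $S_m$ is the ratio of the two top coefficients in $X$ of the resultant of $p-Zq$ and $\alpha'X-\alpha$ with respect to $s$.

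\begin{lemma}\label{inverse}
a) For each $f\in G_d$ we have $S_3\neq0$. The function
$$\psi=Z^2-S_2/S_3\in k(Z,T)$$
is regular at $(z(s_0),\theta(s_0))$ for general $s_0$, and its value there is $s_0$.

b) If $f_j\to f$ in $G_d$, then after passing to a subsequence, $\psi_j\to\psi$ near $(z(s_0),\theta(s_0))$ for general $s_0$.
\end{lemma}

\pf Pass to a subsequence as in Lemma~\ref{project}, and let $s_0$ be general. We may assume that $Z_0^2$ differs from all the $\beta_\nu$. We may also assume that it differs from all the $\sigma_\nu(Z_0)$, since the even function $z(Z^2)$ is not identically $Z$. Put
$$\theta_{j,\nu}=\theta_j\circ\sigma_{j,\nu},\qquad \omega_{j,\nu,m}(Z)=\frac{\sigma_{j,\nu}'(Z)}{(Z^2-\sigma_{j,\nu}(Z))^m},$$
and define $\theta_\nu$ and $\omega_{\nu,m}$ in the same way for $\nu\leq r_0$. Then
$$S_{j,m}=\sum_{\nu=1}^r\frac{\omega_{j,\nu,m}}{T-\theta_{j,\nu}},\qquad S_m=\sum_{\nu=1}^{r_0}\frac{\omega_{\nu,m}}{T-\theta_\nu}.$$

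After shrinking $\Delta$, we have $\omega_{j,\nu,m}\to\omega_{\nu,m}$ uniformly for $\nu\leq r_0$. For $\nu>r_0$ we claim that $\omega_{j,\nu,m}\to0$ uniformly. If $\beta_\nu$ is finite, then $\sigma_{j,\nu}'\to0$ by Cauchy's estimates, while the denominator stays away from zero. If $\beta_\nu=\infty$, then $\tau_j=1/\sigma_{j,\nu}$ and its derivative tend to zero, and
$$\omega_{j,\nu,m}=-\frac{\tau_j'\,\tau_j^{m-2}}{(Z^2\tau_j-1)^m}\longrightarrow0$$
because $m\geq2$. This proves the claim.

Let $T_0=\theta(s_0)$. By Lemma~\ref{project}, on the bidisc $\Delta\times\{|T-T_0|<\epsilon/2\}$ we have $|T-\theta_{j,\nu}|\geq\epsilon/2$ for $\nu\neq1$ and large $j$. Hence
$$R_{j,m}=(T-\theta_{j,1})S_{j,m}=\omega_{j,1,m}+(T-\theta_{j,1})\sum_{\nu=2}^r\frac{\omega_{j,\nu,m}}{T-\theta_{j,\nu}}$$
is holomorphic on the bidisc. The terms with $\nu>r_0$ tend to zero, so $R_{j,m}$ converges uniformly to $R_m=(T-\theta_1)S_m$.

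On the curve $T=\theta_1(Z)$ we have $R_m=\omega_{1,m}$, which does not vanish. In particular $S_3\neq0$. Moreover $\psi=Z^2-R_2/R_3$ is regular at $(Z_0,T_0)$, with value
$$Z_0^2-\big(Z_0^2-\sigma_1(Z_0)\big)=s_0 .$$
This proves (a). Since $R_3(Z_0,T_0)\neq0$, the functions $\psi_j=Z^2-R_{j,2}/R_{j,3}$ converge to $\psi$ near $(Z_0,T_0)$, which proves (b). \qed

\subsection{The shears}

\noindent{\it Proof of Theorem~\ref{straight}:} For $t\in[0,1]$ define polynomial automorphisms
\begin{align*}
a_t(x)&=\big(x_1+tx_n^M,\ \dots,\ x_{n-1}+tx_n^{M^{n-1}},\ x_n\big),\\
b_t(x)&=\Big(x_1,\ x_2+t\sum_{i=3}^nx_1^{(i-2)N}x_i,\ x_3,\ \dots,\ x_n\Big).
\end{align*}
Then $a_1(0,s)=c(s)$. For $f\in G_d$ we have $b_1\circ\gamma=(\eta,\gamma^n)$, where
$$\eta=(z,\theta,\gamma^3,\dots,\gamma^{n-1})\in k(s)^{n-1}.$$
The function $\psi$ is nonconstant by Lemma~\ref{inverse}a, so we can form $\chi=\psi-\gamma^n\circ\psi\in k(Z,T)$. Set
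$$u_{f,t}(x)=\big(x',\ x_n+t\chi(x_1,x_2)\big),\qquad v_{f,t}(x)=\big(x'-t\eta(x_n),\ x_n\big).$$
Since $n\geq3$, the function $\chi(x_1,x_2)$ does not involve $x_n$. So both maps are birational, and their inverses are obtained by changing the sign of $t$. They form a bounded set.

Let $(f_j,t_j)\to(f,t)$. By Lemmas~\ref{curve}a and \ref{inverse}, along a subsequence and for general $s_0$,
\begin{equation}\label{near}
u_{f_j,t_j}\to u_{f,t}\ \text{ near }(\eta(s_0),\gamma^n(s_0)),\qquad v_{f_j,t_j}\to v_{f,t}\ \text{ near }(\eta(s_0),s_0).
\end{equation}
Thus $u$ and $v$ are continuous maps $G_d\times[0,1]\to G$, by Corollary~\ref{criterion}. As $G$ is a topological group,
$$(f,t)\longmapsto v_{f,t}\,u_{f,t}\,b_t\,f\,a_t$$
is a homotopy from the inclusion to the map $f\mapsto g_f=v_{f,1}u_{f,1}b_1fa_1$.

It remains to check that $f\mapsto g_f$ is a controlled family. It is bounded. For general $s_0$, the five factors of $g_f$ act in turn by
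$$(0,s_0)\mapsto c(s_0)\mapsto\gamma(s_0)\mapsto(\eta(s_0),\gamma^n(s_0))\mapsto(\eta(s_0),s_0)\mapsto(0,s_0),$$
where the fourth step uses Lemma~\ref{inverse}a. Each factor is a local isomorphism at the point shown, so $g_f\in\Gamma$. If $f_j\to f$, then by Lemma~\ref{curve}a and (\ref{near}) there are a subsequence and an $s_0$ for which each factor converges near the point shown. Hence $g_{f_j}\to g_f$ near $(0,s_0)$. \qed

\section{The topological type of a Cremona group}

\subsection{The main theorem}

Theorems~\ref{flow} and \ref{straight} combine to give:

\begin{theorem}\label{null}
If $n\geq3$, then each inclusion $G_d\subset G$ is homotopic to the constant map $1$. In particular $\pi_i(G)=0$ for all $i$.
\end{theorem}

To pass from homotopy to homeomorphism, we use the following theorem of Sakai \cite{sakai}. A {\it compact pair} $(K,K_0)$ will mean a finite-dimensional compact metric space together with a closed subset.

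\begin{theorem}[Sakai]\label{sakai}
Let $X$ be the direct limit of an increasing sequence of finite-dimensional compact metric spaces.

a) If for every compact pair, every embedding $K_0\to X$ extends to an embedding of $K$, then $X$ is homeomorphic to $\R^\infty$.

b) If every such embedding extends to an embedding of a neighborhood of $K_0$ in $K$, then $X$ is a manifold modeled on $\R^\infty$.
\end{theorem}

For the Cremona groups it is enough to find continuous extensions:

\begin{lemma}\label{embed}
Let $n\geq2$, let $(K,K_0)$ be a compact pair, and let $\Phi:K\to G$ be continuous and injective on $K_0$. Then some embedding $K\to G$ agrees with $\Phi$ on $K_0$.
\end{lemma}

\pf Choose $d$ with $\Phi(K)\subset G_d$, an embedding $\iota:K\to\R^{m-1}$, and a continuous function $\mu:K\to[0,1]$ with zero set $K_0$. The map $\xi=\mu\cdot(1,\iota):K\to\R^m$ vanishes exactly on $K_0$ and is injective on $K-K_0$. Define a continuous homomorphism $\rho:\R^m\to G$ by
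$$\rho(\lambda)(x)=\Big(x_1+\sum_{i=1}^m\lambda_ix_2^{d^n+i},\ x_2,\ \dots,\ x_n\Big),$$
and put $\Phi'(y)=\Phi(y)\rho(\xi(y))$. This agrees with $\Phi$ on $K_0$.

Suppose $\Phi'(y)=\Phi'(y')$. Then $\rho(\xi(y)-\xi(y'))=\Phi(y)^{-1}\Phi(y')$ has degree at most $d^n$. Hence $\xi(y)=\xi(y')$ and $\Phi(y)=\Phi(y')$, which forces $y=y'$. So $\Phi'$ is a continuous injection from a compact space to a Hausdorff space. \qed

\noindent{\it Proof of Theorems~\ref{main} and \ref{plane}a:} By Corollary~\ref{limit}, $G$ is the direct limit of compact polyhedra $X_i\subset G_i$. Let $(K,K_0)$ be a compact pair and $\phi:K_0\to G$ an embedding. Its image lies in some $X_i$. A compact polyhedron is an absolute neighborhood retract, so $\phi$ extends to a map $\phi:V\to X_i$ on a compact neighborhood $V$ of $K_0$. Lemma~\ref{embed} and Theorem~\ref{sakai}b now show that $G$ is an $\R^\infty$-manifold for all $n\geq2$.

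Suppose $n\geq3$. By Theorem~\ref{null} there is a homotopy $\Psi:G_i\times[0,1]\to G$ from the inclusion to $1$. Choose a continuous $\mu:K\to[0,1]$ that is $0$ on $K_0$ and $1$ outside the interior of $V$. Then $y\mapsto\Psi(\phi(y),\mu(y))$, extended by $1$ outside $V$, is a continuous extension of $\phi|_{K_0}$ to $K$. By Lemma~\ref{embed} and Theorem~\ref{sakai}a, $G$ is homeomorphic to $\R^\infty$. In particular it is contractible. \qed

\subsection{Homogeneous spaces}

\begin{corollary}
Let $n\geq3$, and let $H\subset G$ be a closed subgroup that is a Lie group in the induced topology. Then $H\backslash G$ is a classifying space for $H$.
\end{corollary}

\pf The quotient map of a Hausdorff topological group by a closed Lie subgroup is a locally trivial principal bundle (\cite{palais}, \S4.1). Here the base is regular and $\sigma$-compact, hence paracompact, and the total space is contractible. So the bundle is universal. \qed

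For $H=\PGL_{n+1}(k)$, the coset $Hf$ corresponds to the homaloidal linear system that defines $f$. Thus over $\C$ the space of all such systems has rational cohomology ring $\mathbb Q[c_2,\dots,c_{n+1}]$, with $c_i$ in degree $2i$.

\subsection{Remarks on the plane}

When $n=2$, the map $u_{f,t}$ of \S5 need not be birational. This reflects a real difference, since there are rational plane curves that no Cremona transformation takes to a line (see \cite{mp2}). For loops over $\C$, however, a general point can take the place of the curve $c$.

\bigskip

\noindent{\it Proof of Theorem~\ref{plane}b:} The group $G=\Cr_2(\C)$ is path-connected by \cite{bz}, Theorem 3. By Corollary~\ref{limit} and simplicial approximation, any loop is homotopic to a semialgebraic loop $\tau\mapsto f_\tau$ in some $G_d$.

Let $\hat H_d$ be the space of presentations of degree $\leq d$ and norm one. The map $\hat H_d\to G_d$ is proper and semialgebraic. Its fibers are unit spheres in nonzero complex vector spaces, so they are connected. By semialgebraic choice (\cite{vdd}, Chapter 6), the loop has a semialgebraic lift to $\hat H_d$. This lift is continuous except at finitely many points, where it has one-sided limits in the same fiber. We let the loop pause at these points and at its endpoint, and insert semialgebraic paths in the fibers. Thus we may assume that $f_\tau$ is presented by a continuous semialgebraic loop $h_\tau$.

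The polynomial $J_\tau=h_{\tau,0}\cdot(h_{\tau,0}^4\det Df_\tau)$ is nonzero for every $\tau$. Hence the semialgebraic set $\{(\tau,x):J_\tau(x)=0\}$ has real dimension at most $3$, and its projection to $\C^2$ misses some point $x_0$. Every $f_\tau$ is a local isomorphism at $x_0$, and $f_{\tau_j}\to f_\tau$ near $x_0$ whenever $\tau_j\to\tau$. Composing with translations, which does not change the free homotopy class, we may assume that $x_0=0$ and $f_\tau(0)=0$. As in Lemma~\ref{attract}, the maps $t^{-1}f_\tau(tx)$ then give a homotopy to the loop $Df_\tau(0)$ in $\GL_2(\C)$.

Finally, $\pi_1\GL_2(\C)$ is generated by the loop $(\lambda x_1,x_2)$, $|\lambda|=1$. In $G$ this loop bounds the disc
$$\big((\lambda+(1-|\lambda|)x_2)\,x_1,\ x_2\big),\qquad|\lambda|\leq1 .$$
So every loop in $G$ is null-homotopic. \qed

\section{Appendix: Basic properties of the filtration}

We use the triangulability of compact semialgebraic sets, and the following theorem of Brumfiel (\cite{brumfiel}; see also \cite{vdd}, Chapter 10). Let $X$ be a locally compact semialgebraic set, and let $\mathcal R\subset X\times X$ be a closed semialgebraic equivalence relation whose projections to $X$ are proper. Then there is a proper continuous semialgebraic map from $X$ onto a semialgebraic set, whose fibers are the equivalence classes.

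\begin{proposition}\label{semi}
$G_d$ can be identified with a locally compact semialgebraic set, in such a way that $\pi_d:H_d\to G_d$ is proper and semialgebraic.
\end{proposition}

\pf The set $H_d$ is semialgebraic and locally compact. Let $\mathcal R$ be the closed subset of $W_d\times H_d$ consisting of the pairs $(h,h')$ with $h_ih'_0=h'_ih_0$ for all $i$. For such a pair we have $h_0\neq0$, and $h$ presents the same map as $h'$. So $\mathcal R$ is the equivalence relation on $H_d$ defined by $\pi_d$. Its second projection is proper because $W_d$ is compact, and by symmetry so is its first. Now apply Brumfiel's theorem. A proper surjection of metric spaces is a quotient map and preserves local compactness, so the resulting set is $G_d$ and is locally compact. \qed

Properness and local compactness were already proved in \cite{bf}, \S5.

\begin{corollary}\label{limit}
There are compact semialgebraic subsets $X_i\subset G_i$, with $X_1\subset X_2\subset\cdots$, such that every compact subset of $G$ lies in some $X_i$. The group $G$ is the direct limit of the $X_i$, and each $X_i$ is a compact polyhedron.
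\end{corollary}

\pf Write each $G_d$ as a union of compact sets $K_{d,1}\subset K_{d,2}\subset\cdots$, each in the interior of the next. Any compact subset of $G_i$ lies in a compact semialgebraic subset, namely the intersection of $G_i$ with a finite union of small closed balls. So we can choose $X_i$ inductively to contain $X_{i-1}$ and the $K_{d,i}$ with $d\leq i$. A compact subset of $G$ lies in some $G_d$, hence in some $X_i$. If a subset of $G$ meets every $X_i$ in a closed set, then it meets every $G_d$ in a closed set by local compactness, and so it is closed. \qed

\begin{thebibliography}{99}

\bibitem{bcw} H. Bass, E. Connell and D. Wright, The Jacobian conjecture: reduction of degree and formal expansion of the inverse, {\it Bull. Amer. Math. Soc.} 7 (1982), 287--330.

\bibitem{blanc} J. Blanc, Groupes de Cremona, connexit\'e et simplicit\'e, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010), 357--364.

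\bibitem{bf} J. Blanc and J.-P. Furter, Topologies and structures of the Cremona groups, {\it Ann. of Math.} 178 (2013), 1173--1198.

\bibitem{bz} J. Blanc and S. Zimmermann, Topological simplicity of the Cremona groups, {\it Amer. J. Math.} 140 (2018), 1297--1309.

\bibitem{brumfiel} G. Brumfiel, Quotient spaces for semialgebraic equivalence relations, {\it Math. Z.} 195 (1987), 69--78.

\bibitem{ccmrz} C. Ciliberto, M. A. Cueto, M. Mella, K. Ranestad and P. Zwiernik, Cremona linearizations of some classical varieties, arXiv:1403.1814.

\bibitem{vdd} L. van den Dries, {\it Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

\bibitem{gaitsgory} D. Gaitsgory, Contractibility of the space of rational maps, {\it Invent. Math.} 191 (2013), 91--196.

\bibitem{gm} L. Gutzwiller and S. A. Mitchell, The topology of Birkhoff varieties, {\it Transform. Groups} 14 (2009), 541--556.

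\bibitem{kaliman} S. Kaliman, Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to automorphisms of $k^n$, {\it Proc. Amer. Math. Soc.} 113 (1991), 325--334.

\bibitem{mp} M. Mella and E. Polastri, Equivalent birational embeddings, {\it Bull. Lond. Math. Soc.} 41 (2009), 89--93.

\bibitem{mp2} M. Mella and E. Polastri, Equivalent birational embeddings II: divisors, arXiv:0906.4859.

\bibitem{palais} R. Palais, On the existence of slices for actions of non-compact Lie groups, {\it Ann. of Math.} 73 (1961), 295--323.

\bibitem{sakai} K. Sakai, On $\R^\infty$-manifolds and $Q^\infty$-manifolds, {\it Topology Appl.} 18 (1984), 69--79.

\bibitem{srinivas} V. Srinivas, On the embedding dimension of an affine variety, {\it Math. Ann.} 289 (1991), 125--132.

\end{thebibliography}

\end{document}
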